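# Unbounded Families of Compact Calabi–Yau Categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct ℤ-graded categories of closed curves on hyperbolic surfaces, with coefficients in the derived category of an abelian variety, and prove that they are smooth, proper and Calabi–Yau. In every dimension $d\ge4$ this gives infinitely many deformation classes of such categories, and none of the examples embeds in the derived category of a smooth proper variety.

**Contents.** 1. Introduction. 2. Closed curves with coefficients. 3. Hochschild homology and duality. 4. Unbounded families.

## 1. Introduction

The wrapped Fukaya category of a punctured surface is modelled by a gentle $A_\infty$-algebra [Bo, HKK]. Bocklandt and van de Kreeke [BK] determined the curved deformations of these algebras for arc collections without loops or two-cycles. A curvature term at every puncture closes up the surface, so deformation offers a combinatorial route to compact, that is smooth and proper, Calabi–Yau categories. The price is the grading: a ℤ-grading survives only if the closed surface has Euler characteristic zero. For example, the compact fibres in the graded theory of [BSW] are pillowcases.

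The standard ℤ-graded examples come from algebraic geometry instead, as derived categories of Calabi–Yau varieties and orbifolds or as components of derived categories of other varieties [Ku]. This raises two questions. Does every compact Calabi–Yau category embed in the derived category of a smooth proper variety? Are there finitely many families in each dimension? The first is the Calabi–Yau case of a question of Orlov [Or]. The second is the categorical form of the finiteness problem for Calabi–Yau manifolds.

We show that both answers are negative. **For every $d\ge4$ there are connected, smooth and proper Calabi–Yau categories of dimension $d$ whose deformation spaces have arbitrarily large dimension, and which do not embed in the derived category of any smooth proper variety or orbifold** (Theorem 4.2). For $d\ge6$ we can also arrange $\mathrm{HH}^1=0$, the analogue of $b_1=0$. For $d\geq 7$ we obtain compact Calabi–Yau categories without stability conditions. The dimensions $d\le 3$ are not settled here.

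The idea is to cancel the Euler class of a hyperbolic surface against that of a local system of categories. This is possible because, on a product of at least three copies of an elliptic curve, a large shift is a product of few commutators of autoequivalences. To carry this out we use a single curvature term, attached to the circle at infinity, and define our category as the kernel of a boundary functor. Properness and duality come from the dynamics of the surface group on that circle. Smoothness comes from Poincaré duality.

Several ingredients are borrowed. The dg category of arcs is due to Dyckerhoff and Kapranov [DK] and Igusa and Todorov [IT]. Its relation between rotation and shift is explained by Lurie [Lu]. For other constructions of surface categories with coefficients see Mamaev [Mam]. We describe the kernel of a localization by an ideal of morphisms, as in [Kr, Ef], and our smoothness argument is modelled on the generation criteria of [Ab, Ga]. The closest analogue of the main theorem that we know is the unboundedness of symplectic manifolds with $c_1=0$, proved by Fine and Panov [FP]. Our proofs use no Floer theory.

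## 2. Closed curves with coefficients

A **category** is a small ℤ-graded dg category over ℂ up to Morita equivalence, so we freely add shifts, cones and summands. Functors, isomorphisms and group actions are understood in the resulting ∞-category, and all tensor products are derived. We write $\operatorname{Ind}\mathcal A$ for the category of all right modules. A category is **proper** if its morphism complexes have finite-dimensional total cohomology, and **smooth** if its diagonal bimodule is compact.

### 2.1. The category of arcs

**Definition 2.1.** An **arc** is a strictly increasing real sequence $a=(a_i)_{i\in\mathbb Z}$ with $a_{i+2}=a_i+1$. We also write $a=(a_0,a_1)$. For two arcs put
$$\mathcal T^n(a,b)=\{(f_i)\in\mathbb C^{\mathbb Z}\mid f_{i+2}=f_i,\ \ f_i=0\text{ unless }a_i\le b_{i+n}\}.$$
For $f$ of degree $n$ define
$$(f'f)_i=f'_{i+n}f_i,\qquad (df)_i=f_i-(-1)^nf_{i+1}.$$
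Let $X\subset S^1=\mathbb R/\mathbb Z$ have preimage $\tilde X\subset\mathbb R$. The arcs with entries in $\tilde X$ form a dg category $\mathcal T=\mathcal T_X$. Replacing $\le$ by $<$ defines a dg ideal $\mathcal I$. The **boundary functor** is the projection $\partial:\mathcal T\to\mathcal U:=\mathcal T/\mathcal I$.

**Remark 2.2.** The angles around one marked point of a gentle algebra form an oriented cycle, and the basic deformation in [BK] has one full turn as its curvature. An arc is a factorization $a_0\to a_1\to a_0+1$ of this curvature, for the cycle with vertex set $X$.

The differential of $\mathcal U$ is zero. In $\mathcal U$ every arc has two idempotents $e_0,e_1$, one for each endpoint, and $\mathcal U$ is the direct sum of one copy of $\operatorname{Perf}\mathbb C$ for each point of $X$.

Increasing homeomorphisms of ℝ that preserve $\tilde X$ and commute with $z:x\mapsto x+1$ act strictly on $\mathcal T$ and $\mathcal U$. They commute with the functor $s$ given by $(sa)_i=a_{i+1}$ and $(sf)_i=f_{i+1}$. The sequence $((-1)^i)$ is a closed natural isomorphism $a\to sa$ of degree $-1$. Hence, compatibly with $\partial$,
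$$s\cong[1],\qquad z=s^2\cong[2].$$

If $a_i\le b_i$ for all $i$, the constant sequence $1$ is a closed morphism $a\to b$. We call it a **crossing map** if $a_i<b_i<a_{i+1}$ for all $i$. Crossing maps lie in $\mathcal I$.

**Lemma 2.3.** The spaces $H^n\mathcal T(a,b)$ and $H^n\mathcal I(a,b)$ have dimension at most one, and
$$H^n\mathcal T(a,b)\ne0\iff b_{i+n-1}<a_i\le b_{i+n}\ \text{ for all }i,$$
$$H^n\mathcal I(a,b)\ne0\iff b_{i+n-1}\le a_i< b_{i+n}\ \text{ for all }i.$$
A product of nonzero classes is nonzero whenever it lands in a nonzero group. In particular the following pairing is perfect:
$$H^{1-n}\mathcal T(b,a)\otimes H^n\mathcal I(a,b)\to H^1\mathcal I(a,a)=\mathbb C .$$

*Proof.* A cocycle of degree $n$ is a multiple of $((-1)^{ni})$, so a nonzero one exists exactly when both components are allowed in degree $n$. It is a coboundary exactly when some component is allowed in degree $n-1$. The product of two such sequences is again one, up to sign. ∎

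**Lemma 2.4.**

1. For $p<x<y<p+1$ in $\tilde X$, the cone of $(p,x)\to(p,y)$ is $(x,y)$. The functor $x\mapsto(p,x)$ is an equivalence from the linear category of the ordered set $\tilde X\cap(p,p+1)$ to $\mathcal T$.
2. If $X$ is dense, the modules $\mathcal I(-,b)$ and $\mathcal I(a,-)$ are sequential colimits of representable modules along crossing maps. In particular $\mathcal I\otimes_{\mathcal T}\mathcal U=0$.

*Proof.* (1) The definition of $\mathcal T(-,b)$ and Lemma 2.3 also apply to the degenerate sequence $b=(x,x)$, and give an acyclic module. The sequence
$$0\to\mathcal T(-,(p,x))\to\mathcal T(-,(p,y))\oplus\mathcal T(-,(x,x))\to\mathcal T(-,(x,y))\to0$$
is exact in each component. This identifies the cone, so the arcs $(p,x)$ generate. Full faithfulness follows from Lemma 2.3.

(2) Choose arcs $b^m$ with $b^m_i\in(b_{i-1},b_i)$ increasing strictly to $b_i$. Then $\mathcal I(-,b)=\bigcup_m\mathcal T(-,b^m)$. For $\mathcal I(a,-)$, approximate $a$ from above. The last claim holds because $\partial$ kills the transition maps. ∎

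### 2.2. Coefficient systems

Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be a cocompact discrete group, acting on the circle at infinity of the hyperbolic plane. The lifts of its elements to ℝ form a central extension $\tilde\Gamma$ of $\Gamma$ by $\langle z\rangle$. We write $\tilde h$ for a lift of $h$. From now on $X$ is a nonempty finite union of free $\Gamma$-orbits, so it is dense.

We use two classical facts. The pairs of fixed points of hyperbolic elements of $\Gamma$ are dense in $S^1\times S^1$. Every sequence of distinct elements of $\Gamma$ has a subsequence that converges to a constant map on the complement of one point.

**Definition 2.5.** A **coefficient system** consists of

- a smooth and proper category $\mathcal D$;
- a homomorphism $\rho:\tilde\Gamma\to\operatorname{Auteq}\mathcal D$ to the group of isomorphism classes of autoequivalences, with $\rho(z)=[-2]$;
- an action of $\Gamma$ on the arrow $\partial:\mathcal T\otimes\mathcal D\to\mathcal U\otimes\mathcal D$, in which $h$ acts by $\tilde h\otimes\rho(\tilde h)$ up to isomorphism.

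**Lemma 2.6.** If $\Gamma$ is torsion-free, every such pair $(\mathcal D,\rho)$ extends to a coefficient system.

*Proof.* An action is a functor on $B\Gamma$, which is a wedge of circles with one 2-cell attached. Let each generator $h$ act by $\tilde h\otimes\rho(\tilde h)$. The relator then acts by $z^r\otimes[-2r]$ for some $r$. This automorphism of the arrow is isomorphic to the identity, and any such isomorphism extends the functor over the 2-cell. ∎

Put $\mathcal A=\mathcal T\otimes\mathcal D$. After passing to equivalent dg models we may assume that the action is strict, and form skew group categories.

**Definition 2.7.** Put $\mathcal W=\mathcal A\rtimes\Gamma$ and $\mathcal V=(\mathcal U\otimes\mathcal D)\rtimes\Gamma$. The **category of closed curves** is
$$\mathcal C=\ker(\partial:\mathcal W\to\mathcal V).$$

Write $a_P$ for the image of $a\otimes P$ in $\mathcal W$. Then
$$\mathcal W(a_P,b_Q)=\bigoplus_{h\in\Gamma}\mathcal T(a,\tilde hb)\otimes\mathcal D(P,\rho(\tilde h)Q).\tag{2.1}$$
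Let $\mathcal I_{\mathcal W}$ be the fibre of the map of $\mathcal W$-bimodules $\mathcal W\to\mathcal V$. It is given by (2.1) with $\mathcal I$ in place of $\mathcal T$. Since $\Gamma$ acts freely on $X$, the category $\mathcal V$ is a finite sum of copies of $\mathcal D$. We also call $a_P\to b_P$ a crossing map if $a\to b$ is one.

**Lemma 2.8.** The functor $\partial_!:\operatorname{Ind}\mathcal W\to\operatorname{Ind}\mathcal V$ is a localization. The projection $J$ onto its kernel $\mathcal K$ is the tensor product with $\mathcal I_{\mathcal W}$. The objects $J(b_P)$ generate $\mathcal K$, and each of them is a sequential colimit of crossing maps. The same holds for the opposite categories.

*Proof.* Let $\partial^*$ be restriction of modules, and let $J$ be the fibre of $\mathrm{id}\to\partial^*\partial_!$. This is the tensor product with $\mathcal I_{\mathcal W}$. By (2.1) and Lemma 2.4 we have $J(b_P)=\operatorname{colim}b^m_P$, so $\partial_!J=0$. Hence the counit $\partial_!\partial^*\to\mathrm{id}$ is invertible on the image of $\partial_!$, which generates. All claims follow. ∎

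### 2.3. Closed geodesics

**Definition 2.9.** An element $\gamma\in\tilde\Gamma$ is **neutral** if it lifts a hyperbolic element, has fixed points on ℝ, and satisfies $\rho(\gamma)=\mathrm{id}$. Its fixed points form an arc $\ell$, the **axis**, which we index so that $\ell_0$ is repelling and $\ell_1$ is attracting.

*From now on we assume that a neutral element exists.*

For neutral $\gamma$ we fix a natural isomorphism $(\gamma a)_P\cong a_P$ compatible with $\partial$. Choose $a\in\mathcal T$ with $\ell_{i-1}<a_i<\ell_i$. Then $\gamma a_0<a_0$ and $\gamma a_1>a_1$, and the componentwise minimum of $a$ and $\gamma a$ is an arc $c=(\gamma a_0,a_1)$. We get two maps
$$\alpha:c_P\to a_P,\qquad\beta:c_P\to(\gamma a)_P\cong a_P.$$
The map $\partial\alpha$ identifies the summands $e_1$ and kills $e_0$. The map $\partial\beta$ identifies the summands $e_0$ and kills $e_1$. So $\partial(\alpha-\beta)$ is invertible, and we obtain a functor
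$$\Phi_\gamma:\mathcal D\to\mathcal C,\qquad P\mapsto\operatorname{cone}(\alpha-\beta).$$

**Lemma 2.10.** For every crossing map $a\to b$ there is a neutral element whose axis satisfies $a_i<\ell_i<b_i$.

*Proof.* Choose closed intervals $I_i\subset(a_i,b_i)$ with nonempty interior and $I_{i+2}=I_i+1$. A neutral element $n$ moves points up on some open interval of the circle. By density of axes, some $t\in\Gamma$ maps the complement of the interior of $I_1$ into that interval.

The conjugate $p=\tilde t^{-1}n\tilde t$ has fixed points, and it moves every point outside the interiors of the odd intervals up. In the same way we find a conjugate $q$ that moves every point outside the interiors of the even intervals down.

For large $M$, the map $q^M$ sends $I_1$ into $I_0$, and $p^M$ sends $I_0$ into the interior of $I_1$. Likewise $p^{-M}$ sends $I_0$ into $I_{-1}$, and $q^{-M}$ sends $I_{-1}$ into the interior of $I_0$. So $p^Mq^M\in\ker\rho$ has an attracting fixed point in $I_1$ and a repelling one in $I_0$. ∎

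**Proposition 2.11.** We have $\mathcal K=\operatorname{Ind}\mathcal C$. Thus $\mathcal C\to\mathcal W\to\mathcal V$ is an exact sequence of categories.

*Proof.* By Lemma 2.8 it suffices to factor every crossing map $f:a_P\to b_P$ through an object of $\mathcal C$. Choose $\gamma$ as in Lemma 2.10. After replacing it by a power we have $\gamma a_0<b_{-1}$ and $\gamma b_0>a_1$. Lemma 2.3 then gives
$$H^0\mathcal T(c,b)=0=H^0\mathcal T(c,\gamma b).$$
Hence $f\alpha=f\beta=0$, and $f$ factors through $\Phi_\gamma(P)$. ∎

**Lemma 2.12.** Let $\Gamma$ be torsion-free. Let $\gamma,\delta$ be neutral elements representing simple closed geodesics that meet exactly once. Then there is an autoequivalence $G$ of $\mathcal D$ such that, naturally in $P$ and $Q$,
$$H^*\mathcal C(\Phi_\gamma P,\Phi_\delta Q)\cong H^*\mathcal D(P,GQ).$$

*Proof.* Let $\ell'$ be the axis of $\delta$, and let $a',c'$ be the arcs defining $\Phi_\delta$. The sequence
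$$0\to\bigoplus_{n\in\mathbb Z}\mathcal T(-,\delta^nc')\to\bigoplus_{n\in\mathbb Z}\mathcal T(-,\delta^na')\to\mathcal T(-,\ell')\to0$$
is exact, because each of its components is zero or the augmented chain complex of an interval in ℤ. So $\Phi_\delta Q$ restricts to the $\mathcal A$-module
$$\bigoplus_{h\in\Gamma/\langle\delta\rangle}\mathcal T(-,\tilde h\ell')\otimes\mathcal D(-,\rho(\tilde h)Q).$$

The complex $\mathcal C(\Phi_\gamma P,\Phi_\delta Q)$ is the fibre of $\alpha^*-\beta^*$ on this module. The group $\langle\gamma\rangle$ permutes the summands freely, so this map splits over the double cosets $\langle\gamma\rangle h\langle\delta\rangle$. On cohomology, the part indexed by $h$ is obtained by applying $H^*\mathcal T(-,\tilde h\ell')\otimes H^*\mathcal D(P,\rho(\tilde h)Q)$ to the zigzag
$$\cdots\to a\leftarrow c\to\gamma a\leftarrow\gamma c\to\cdots.$$

Each step of the zigzag moves one endpoint, alternately on the two sides of the axis $\ell$ of $\gamma$. Each endpoint of $h\ell'$ is passed in exactly one step. By Lemma 2.3, the nonzero terms are those between these two steps, and the maps between them are isomorphisms.

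The number of these terms is odd if $h\ell'$ crosses $\ell$, and even otherwise. A zigzag of isomorphisms with an even number of terms contributes nothing. One with an odd number contributes a single term. Exactly one double coset gives a crossing, and $G$ is a shift of the corresponding $\rho(\tilde h)$. ∎

### 2.4. Properness

**Lemma 2.13.** Let $a'\to a$ and $b'\to b$ be crossing maps. The induced map $H^*\mathcal T(a,\tilde hb')\to H^*\mathcal T(a',\tilde hb)$ vanishes for all but finitely many $h\in\Gamma$.

*Proof.* If it is nonzero in degree $n$, then Lemma 2.3 gives
$$a_i\le\tilde hb'_{i+n}<\tilde hb_{i+n}<a'_{i+1}\quad\text{for all }i.$$
So $h$ sends two of the four distinct points $b'_0,b_0,b'_1,b_1\in S^1$ into $[a_0,a'_1]$, and the other two into $[a_1,a'_2]$. These closed intervals are disjoint in $S^1$. If there were infinitely many such $h$, then along a subsequence three of the four images would converge to the same point. This is impossible. ∎

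**Lemma 2.14.** Let $M:\mathcal W^{op}\otimes\mathcal W\to\mathcal Q$ be a functor such that $M(f,f')$ is nullhomotopic for all crossing maps $f,f'$. Then $M$ vanishes on $\mathcal C^{op}\otimes\mathcal C$.

*Proof.* Extend $M$ to a functor $\operatorname{Ind}\mathcal W^{op}\times\operatorname{Ind}\mathcal W\to\operatorname{Ind}\mathcal Q$ that preserves colimits in each variable. On a pair of the generators from Lemma 2.8, its value is a sequential colimit of zero maps, hence zero. So it vanishes on the two kernels, which contain $\mathcal C^{op}$ and $\mathcal C$. Finally, $\mathcal Q\to\operatorname{Ind}\mathcal Q$ is fully faithful. ∎

**Proposition 2.15.** The category $\mathcal C$ is proper.

*Proof.* Let $\mathcal Q$ be the quotient of the category of complexes of countable dimension by the perfect complexes, and let $M=\mathcal W(-,-)$. By (2.1) and Lemma 2.13, each $M(f,f')$ has finite rank on cohomology. It therefore factors through a perfect complex and vanishes in $\mathcal Q$. Now apply Lemma 2.14. ∎

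## 3. Hochschild homology and duality

### 3.1. Definitions

For a bimodule $M$ over a category $\mathcal B$, put $\mathrm{HH}(\mathcal B;M)=\mathcal B\otimes_{\mathcal B^e}M$. We grade this complex homologically. For an autoequivalence $h$, put $\mathcal B_h=\mathcal B(-,h-)$ and $\mathrm{HH}(\mathcal B;h)=\mathrm{HH}(\mathcal B;\mathcal B_h)$. An exact sequence of categories with compatible autoequivalences gives an exact triangle of these complexes [HSS, §3].

**Definition 3.1.** A proper category $\mathcal B$ is **Calabi–Yau of dimension $d$** if there is a linear form $\operatorname{tr}$ on $\mathrm{HH}_{-d}(\mathcal B)$ for which all the pairings
$$H^{d-n}\mathcal B(y,x)\otimes H^n\mathcal B(x,y)\to H^d\mathcal B(x,x)\to\mathrm{HH}_{-d}(\mathcal B)\to\mathbb C$$
are perfect. It is **connected** if $\mathrm{HH}^{<0}(\mathcal B)=0$ and $\mathrm{HH}^0(\mathcal B)=\mathbb C$.

The trace gives an isomorphism of bimodules $\mathcal B\cong\mathcal B^\vee[-d]$, and so
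$$\mathrm{HH}^i(\mathcal B)\cong\mathrm{HH}_{i-d}(\mathcal B)^\vee.\tag{3.1}$$
If $\mathcal B$ is also smooth, then $\mathrm{HH}^i(\mathcal B)\cong\mathrm{HH}_{d-i}(\mathcal B)$. In the connected case $\mathrm{HH}_{-d}$ is the lowest Hochschild homology group and equals $\mathrm{HC}_{-d}$. So the trace is automatically cyclic.

We will use two conditions on a coefficient system.

- **[CY]** The category $\mathcal D$ is connected and Calabi–Yau of dimension $e$, and $\rho$ acts trivially on $\mathrm{HH}_{-e}(\mathcal D)$. We then put $d=e+1$.
- **[H]** The group $\Gamma$ is torsion-free, $\mathrm{HH}^1(\mathcal D)$ has no nonzero invariants, and there are $\gamma,\delta$ as in Lemma 2.12.

Under [CY], the Hochschild homology of $\mathcal D$ lies in degrees $-e,\dots,e$, and both extreme groups are trivial representations of dimension one. Moreover $\mathrm{HH}_{e-1}(\mathcal D)\cong\mathrm{HH}^1(\mathcal D)\cong\mathrm{HH}_{1-e}(\mathcal D)^\vee$ equivariantly.

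### 3.2. Reduction to group homology

For an automorphism $h$ of the pair $(\mathcal T,\mathcal I)$, put $N_h=\mathcal I\otimes_{\mathcal T^e}\mathcal T_h$. Since $\mathcal U\otimes_{\mathcal T}\mathcal U=\mathcal U$ by Lemma 2.4, there is an exact triangle
$$N_h\to\mathrm{HH}(\mathcal T;h)\to\mathrm{HH}(\mathcal U;h).$$
If $\sigma\in\Gamma$ has order two, we choose the lift with $\tilde\sigma^2=z$. Then $\hat\sigma=s^{-1}\tilde\sigma$ is a strict involution of $(\mathcal T,\mathcal I)$.

**Lemma 3.2.**

1. The homology of $N_1$ is ℂ in degree $-1$, with trivial $\tilde\Gamma$-action. Every $H^1\mathcal I(a,a)$ maps isomorphically onto it.
2. If $h\in\Gamma$ is hyperbolic, then $N_{\tilde h}=0$.
3. If $\sigma\in\Gamma$ has order two, the homology of $N_{\hat\sigma}$ is ℂ in degree $0$.

*Proof.* (1) The homology of $\mathrm{HH}(\mathcal U)$ lies in degree $0$. It has a basis $[x]$, $x\in X$, in which the idempotents $e_0,e_1$ of an arc $a$ have classes $[a_0]$ and $-[a_1]$. By Lemma 2.4, the identities of the arcs $(p,x)$, for fixed $p$, form a basis of $\mathrm{HH}_*(\mathcal T)$. They map to $[p]-[x]$. So the map is injective, and its cokernel is a line in which all $[x]$ agree. Finally, $H^1\mathcal I(a,a)$ is spanned by the boundary of $e_0$.

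In the other two cases $\mathrm{HH}(\mathcal U;-)$ vanishes, because no point of $X$ is fixed.

(2) Changing the lift only shifts $N_{\tilde h}$, so let $\tilde h$ fix a point $p\in\mathbb R$. Hochschild homology commutes with filtered unions. It therefore suffices to treat $\mathcal T_Y$, where $Y\subset X$ is a finite union of $\langle h\rangle$-orbits meeting both sides of the axis.

Let $\mathcal L$ be the linear category of the ordered set $\tilde Y\cap(p,p+1)$. By Lemma 2.4 we have $\mathcal L\simeq\mathcal T_{Y\cup\{p\}}$, and $\mathcal T_Y$ is generated by the cones of the arrows of $\mathcal L$. Inverting all arrows of a totally ordered set leaves a point. So we get a triangle
$$\mathrm{HH}(\mathcal T_Y;\tilde h)\to\mathrm{HH}(\mathcal L;\tilde h)\to\mathbb C.$$
The ordered set consists of two copies of ℤ, one after the other, and $\tilde h$ translates them in opposite directions. The middle term is the sum of their contributions. A copy translated by $r$ contributes
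$$\bigoplus_{x\in\mathbb Z}\mathcal L(x+1,x+r)\to\bigoplus_{x\in\mathbb Z}\mathcal L(x,x+r).$$
This is zero for $r<0$, and the cellular chain complex of a line for $r>0$. The map to ℂ is the augmentation, so it is a quasi-isomorphism.

(3) Choose $p\in\tilde X$ and put $p'=\tilde\sigma p$. The diameter $(p,p')$ is an exceptional object fixed by $\hat\sigma$. Let $\mathcal H$ be generated by the arcs $(p,x)$ with $p<x<p'$. By Lemmas 2.3 and 2.4, the categories $\mathcal H$ and $\hat\sigma\mathcal H$ are orthogonal, receive no morphisms from the diameter, and generate $\mathcal T$ together with it. They are exchanged by $\hat\sigma$, so only the diameter contributes. ∎

For $h\in\Gamma$ put
$$F_h=(\mathcal I\otimes\mathcal D)\otimes_{\mathcal A^e}\mathcal A_h\cong N_{\tilde h}\otimes\mathrm{HH}(\mathcal D;\rho(\tilde h)).$$
For a complex $R$ of $\Gamma$-modules, let $\mathcal W\otimes R$ be the $\mathcal W$-bimodule in which $\Gamma$ acts diagonally from the left, and only on $\mathcal W$ from the right.

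**Proposition 3.3.** Naturally in $R$,
$$\mathrm{HH}(\mathcal C;\mathcal W\otimes R)\cong\mathcal I_{\mathcal W}\otimes_{\mathcal W^e}(\mathcal W\otimes R)\cong C_*\Big(\Gamma;\bigoplus_{h\in\Gamma}F_h\otimes R\Big).$$

*Proof.* The $\mathcal W$-bimodule induced from the diagonal of $\mathcal C$ represents the projection onto $\operatorname{Ind}\mathcal C$. By Lemma 2.8 and Proposition 2.11 it is $\mathcal I_{\mathcal W}$. This gives the first isomorphism. The second holds because $\mathcal I_{\mathcal W}$ is induced from $\mathcal I\otimes\mathcal D$ along the diagonal inclusion $\mathcal A^e\rtimes\Gamma\to\mathcal W^e$. ∎

Thus $\mathrm{HH}(\mathcal C)$ splits into **sectors** indexed by the conjugacy classes of $\Gamma$. The hyperbolic sectors vanish. The identity sector is computed by a spectral sequence
$$E^2_{p,q}=H_p(\Gamma;\mathrm{HH}_q(\mathcal D)),\qquad 0\le p\le2,\tag{3.2}$$
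in which $E^2_{p,q}$ contributes to $\mathrm{HH}_{p+q-1}(\mathcal C)$. No differential meets the column $p=1$.

### 3.3. The Calabi–Yau structure

**Proposition 3.4.** If [CY] holds, then $\mathcal C$ is Calabi–Yau of dimension $d$. If moreover $\Gamma$ is torsion-free, then $\mathcal C$ is connected.

*Proof.* By (3.2), the lowest homology of the identity sector is $\mathrm{HH}_{-e}(\mathcal D)$, in degree $-d$. Define $\operatorname{tr}$ to be the trace of $\mathcal D$ on this line, and zero on the other sectors. By Proposition 3.3 it gives a map of $\mathcal W$-bimodules
$$\theta:\mathcal I_{\mathcal W}\to\mathcal W^\vee[-d].$$
We must show that $\theta$ is invertible on $\mathcal C$.

Evaluate $\theta$ on $(a_P,b_Q)$. Since the trace is supported on the identity sector, it pairs the summand $H^*\mathcal I(a,\tilde hb)\otimes H^*\mathcal D(P,\rho(\tilde h)Q)$ only with the summand
$$Z_h=H^*\mathcal T(\tilde hb,a)\otimes H^*\mathcal D(\rho(\tilde h)Q,P)$$
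of $H^*\mathcal W(b_Q,a_P)$. By Lemmas 2.3 and 3.2(1), this pairing is a tensor product of two perfect pairings. So on cohomology $\theta$ is, up to shift, the inclusion
$$\bigoplus_hZ_h^\vee\subset\prod_hZ_h^\vee.$$

By Lemma 2.13, a pair of crossing maps sends the product into the sum. It therefore acts by zero on the cohomology of the cone of $\theta$. Over a field such a map is nullhomotopic. By Lemma 2.14, the cone vanishes on $\mathcal C$.

If $\Gamma$ is torsion-free there is only the identity sector, and connectedness follows from (3.1). ∎

### 3.4. Smoothness

Assume [CY] and [H], and write $\Delta$ for the diagonal bimodule of $\mathcal C$.

**Lemma 3.5.** The action map $\mathrm{HH}^1(\mathcal C)\otimes\mathrm{HH}_d(\mathcal C)\to\mathrm{HH}_{d-1}(\mathcal C)$ is surjective.

*Proof.* A class in $H^1(\Gamma;\mathbb C)$ is a morphism $\mathbb C\to\mathbb C[1]$ in the derived category of $\Gamma$-modules. Tensoring with $\mathcal W$ and restricting to $\mathcal C$ gives a class in $\mathrm{HH}^1(\mathcal C)$. By Proposition 3.3, it acts on $\mathrm{HH}(\mathcal C)=C_*(\Gamma;F_1)$ by cap product.

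The top homology of $F_1$ gives an equivariant map $\mathbb C[e-1]\to F_1$. This induces maps
$$H_2(\Gamma;\mathbb C)\to\mathrm{HH}_d(\mathcal C),\qquad H_1(\Gamma;\mathbb C)\to\mathrm{HH}_{d-1}(\mathcal C)$$
that are compatible with cap products. The cokernel of the second map embeds in $H_2(\Gamma;\mathrm{HH}_{e-1}(\mathcal D))\cong\mathrm{HH}^1(\mathcal D)^\Gamma=0$. The claim now follows from Poincaré duality for $\Gamma$. ∎

**Lemma 3.6.** Some nonzero morphism $\eta:\Delta\to\Delta[1]$ factors through a compact bimodule.

*Proof.* Put $\Phi=\Phi_\gamma$. Over a smooth and proper category, modules with finite-dimensional cohomology on every object are perfect [TV]. As $\mathcal C$ is proper, $\Phi$ has a right adjoint $\Phi^R$. The two traces give natural isomorphisms
$$\mathcal C(Y,\Phi P)\cong\mathcal C(\Phi P,Y[d])^\vee\cong\mathcal D(P,\Phi^RY[d])^\vee\cong\mathcal D(\Phi^RY[1],P).\tag{3.3}$$
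So $\Phi^R[1]$ is left adjoint to $\Phi$. Define $\eta$ as the composite of unit and counit,
$$\mathrm{id}\xrightarrow{u}\Phi\Phi^R[1]\xrightarrow{\epsilon}\mathrm{id}[1].$$
The bimodule of $\Phi\Phi^R$ is induced from the diagonal of $\mathcal D$, so it is compact.

By (3.3), for any $v:\Phi\Phi^RY[1]\to Y[d]$ the trace of $vu_Y$ equals, up to sign, the trace of the adjoint of $v$. Taking $v=\xi\epsilon_Y$, we get
$$\operatorname{tr}(\xi\eta_Y)=\pm\operatorname{tr}(\Phi^R\xi)\qquad\text{for all }\xi\in H^e\mathcal C(Y,Y).$$

Now let $Y=\Phi_\delta Q$ with $Q\ne0$. By Lemma 2.12, $\Phi^R\Phi_\delta$ is an equivalence. Hence $\Phi^RY\neq0$, and every element of $H^e\mathcal D(\Phi^RY,\Phi^RY)$ has the form $\Phi^R\xi$. One of these elements has nonzero trace, so $\eta_Y\ne0$. ∎

**Theorem 3.7.** If [CY] and [H] hold, then $\mathcal C$ is a connected, smooth and proper Calabi–Yau category of dimension $e+1$.

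*Proof.* Only smoothness remains. Let $\Delta^!$ be the bimodule dual of $\Delta$. As $\mathcal C$ is proper and Calabi–Yau,
$$\Delta^!(x,y)=\operatorname{Hom}_{\mathcal C^e}\big(\Delta,\mathcal C(-,y)\otimes\mathcal C(x,-)\big)\cong\operatorname{Hom}_{\mathcal C}\big(\mathcal C(x,-)^\vee,\mathcal C(-,y)\big)\cong\mathcal C(x[d],y).$$
So evaluation gives a map, natural in the bimodule $M$,
$$\mu_M:\mathrm{HH}(\mathcal C;M)[-d]\cong\Delta^!\otimes_{\mathcal C^e}M\to\operatorname{Hom}_{\mathcal C^e}(\Delta,M).$$
It is invertible for compact $M$, and its source commutes with filtered colimits. Its image in cohomology therefore consists exactly of the morphisms that factor through a compact bimodule.

For $M=\Delta$ we obtain maps $\mu:\mathrm{HH}_{d-i}(\mathcal C)\to\mathrm{HH}^i(\mathcal C)$, which are $\mathrm{HH}^*(\mathcal C)$-linear by naturality. By Lemma 3.6, $\mu$ is nonzero on $\mathrm{HH}_{d-1}$. By Lemma 3.5 it is then nonzero on $\mathrm{HH}_d$. Since $\mathrm{HH}^0(\mathcal C)=\mathbb C$, the identity of $\Delta$ factors through a compact bimodule. So $\Delta$ is compact. ∎

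### 3.5. An obstruction to geometric realization

We use three facts from [Sch]. An exact sequence of categories gives a long exact sequence in $K_0,K_{-1},\dots$. These groups are additive on semiorthogonal decompositions. The group $K_{-1}$ vanishes for the bounded derived category of an abelian category.

**Proposition 3.8.** If [CY] holds, then $K_{-1}(\mathcal C\otimes\mathcal D^{op})\ne0$.

Suppose moreover that $\mathcal C$ is smooth and that $\mathcal D=D^b(A)$ for a smooth projective variety $A$. Then $\mathcal C$ has no fully faithful functor to $D^b(Z)$ for any smooth proper variety or Deligne–Mumford stack $Z$.

*Proof.* Suppose the group vanishes. As $\mathcal V$ is a finite sum of copies of $\mathcal D$, the class of the diagonal in $K_0(\mathcal V\otimes\mathcal V^{op})$ lifts to $K_0(\mathcal W\otimes\mathcal V^{op})$. The Chern character of the diagonal of a smooth and proper category is a nondegenerate tensor in $\mathrm{HH}_*(\mathcal V)\otimes\mathrm{HH}_*(\mathcal V^{op})$ [Sh]. Hence $\mathrm{HH}_*(\mathcal W)\to\mathrm{HH}_*(\mathcal V)$ is surjective, and so $\mathrm{HH}_*(\mathcal C)\to\mathrm{HH}_*(\mathcal W)$ is injective.

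This map preserves sectors. The identity sector of $\mathcal C$ is nonzero in degree $-e-1$. The identity sector of $\mathcal W$ is $C_*(\Gamma;\mathrm{HH}(\mathcal T)\otimes\mathrm{HH}(\mathcal D))$, which lives in degrees $\ge-e$. This is a contradiction.

A smooth and proper full subcategory of $D^b(Z)$ is admissible. An embedding would therefore make $K_{-1}(\mathcal C\otimes\mathcal D^{op})$ a summand of $K_{-1}(D^b(Z\times A))=0$. ∎

## 4. Unbounded families

### 4.1. Shifts as products of commutators

Fix an elliptic curve $E$ with origin $o$, and write $\iota$ for pullback along $-1$ on any power of $E$.

**Lemma 4.1.** Let $e\ge2$ and $m\ge1$. In $\operatorname{Auteq}D^b(E^e)$, each of the shifts $[\pm4em]$ is a product of $2m+1+e$ commutators. The entries can be chosen so that they act trivially on $\mathrm{HH}_{-e}$ and have no common nonzero invariant in $\mathrm{HH}^1$.

*Proof.* On $D^b(E)$, let $S$ be the Fourier–Mukai transform, let $T=-\otimes\mathcal O(o)$, and put $R=TS$. Mukai [Mu, §3] proved that $S^2=\iota[-1]$ and $R^3=[-1]$. Both elements commute with $S$ and $T$.

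Put $S_j=R^jS^{-1}R^{-j}$. Then $S_{j+3}=S_j=S_j^{-1}S^{-2}$, and so
$$T^6=S_1S_2\cdots S_6R^6=S_1S_2S_3S_1^{-1}S_2^{-1}S_3^{-1}\,S^{-6}R^6=[A,B]\,\iota[1],$$
where $A=S_1S_2$ and $B=S_3S_1^{-1}$.

Let $A$ and $B$ act on all factors of $E^e$ at once, and put $L=\mathcal O(6o)^{\boxtimes e}$. Their commutator becomes $\kappa=(-\otimes L)\,\iota\,[-e]$. Therefore
$$[-4em]=\kappa^{4m}\circ(-\otimes L^{-4m}).$$
In any group, $[A,B]^N$ is a product of $\lfloor N/2\rfloor+1$ commutators of words in $A$ and $B$ [Cu]. So $\kappa^{4m}$ is a product of $2m+1$ commutators.

Let $\mathcal P$ be the line bundle $(x+y)^*\mathcal O(o)\otimes x^*\mathcal O(-o)\otimes y^*\mathcal O(-o)$ on $E^2$, and let $t(x,y)=(x,x+y)$. By the theorem of the cube, $t^*\mathcal P\cong\mathcal P\otimes x^*\mathcal O(2o)$. Hence tensoring with $x^*\mathcal O(2No)$ is the commutator of $t^*$ and $-\otimes\mathcal P^N$. Applying this to the coordinates $(x_i,x_{i+1})$ for $i\in\mathbb Z/e$ writes $-\otimes L^{-4m}$ as a product of $e$ commutators. Taking inverses gives the other sign.

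Line bundles and the transvections $t$ act trivially on $\mathrm{HH}_{-e}=H^e(\mathcal O)$. On $H^1(E,\mathcal O)$, the element $B$ acts trivially, and $A$ acts like $S^{-2}=\iota[1]$, which is also trivial. Finally, the $e$ transvections have no common invariant in $\mathrm{HH}^1=H^0(T_{E^e})\oplus H^1(\mathcal O)$. ∎

### 4.2. The main theorem

Two smooth and proper categories are **deformation equivalent** if they are linked by a chain of smooth and proper families over connected schemes of finite type.

**Theorem 4.2.** For every $d\ge4$ there is a sequence of connected, smooth and proper Calabi–Yau categories $\mathcal C_m$ of dimension $d$ with the following properties.

1. The dimension of $\mathrm{HH}^2(\mathcal C_m)$ tends to infinity, and the $\mathcal C_m$ lie in infinitely many deformation classes.
2. No $\mathcal C_m$ embeds in the derived category of a smooth proper variety or Deligne–Mumford stack.

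For $d\ge6$ the sequence can be chosen with $\mathrm{HH}^1(\mathcal C_m)=0$.

*Proof.* Put $e=d-1$ and $\mathcal D=D^b(E^e)$. We give two constructions. In both, (2) follows from Proposition 3.8. The dimensions of the Hochschild homology groups are locally constant in smooth and proper families [Mat, Theorem 1.3]. So by (3.1), the second half of (1) follows from the first.

*Surfaces.* Let $m\ge4$, and let $\Gamma$ uniformize a surface of genus $g=em+1$. Choose lifts $u_i,v_i$ of standard generators that have fixed points on ℝ. Then
$$\tilde\Gamma=\Big\langle u_i,v_i,z\ \Big|\ z\text{ central},\ \prod_{i=1}^g[u_i,v_i]=z^{\pm(2g-2)}\Big\rangle .$$
To define $\rho$ we must write $[\mp(4g-4)]=[\mp4em]$ as a product of $g$ commutators. Since $e\ge3$ and $m\ge4$,
$$2m+1+e\le em=g-1.$$
So we can use Lemma 4.1 for the first $2m+1+e$ handles and send all remaining generators to the identity. In particular $u_g$ and $v_g$ are neutral.

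Lemma 2.6 gives a coefficient system satisfying [CY] and [H], so Theorem 3.7 applies. From (3.1) and (3.2) we get
$$\dim\mathrm{HH}^1(\mathcal C)=2g,\qquad\dim\mathrm{HH}^2(\mathcal C)\ge\dim H_1(\Gamma;\mathrm{HH}_{1-e}(\mathcal D))\ge 2e(2g-2).\tag{4.1}$$

*Orbifold spheres.* Now let $e\ge5$. Write $e=2e_0+f$, with $e_0=2$ if $e$ is odd and $e_0=3$ if $e$ is even. Then $e_0+f$ is odd. Put $\mathcal D_0=D^b(E^{e_0})$ and $\mathcal D_1=D^b(E^f)$, so that $\mathcal D=\mathcal D_0\otimes\mathcal D_0\otimes\mathcal D_1$.

For $m\ge2$, let $\Gamma$ uniformize a sphere with $n=4e_0m+4$ cone points of order two, with standard generators $\sigma_1,\dots,\sigma_n$. The Euler number of $\tilde\Gamma$ is $\pm(2-n/2)$. So $\tilde\sigma_1\cdots\tilde\sigma_n$ is $z^2$ or $z^{n-2}$, which means
$$\hat\sigma_1\cdots\hat\sigma_n=s^{\pm4e_0m}.$$

Put $r=2m+1+e_0$, and note that $n\ge 2r+4$. The word $y_1\cdots y_{2r}y_1^{-1}\cdots y_{2r}^{-1}$ describes a surface of genus $r$, so a change of free basis turns it into a product of $r$ commutators. By Lemma 4.1 we can choose $y_1,\dots,y_{2r}\in\operatorname{Auteq}\mathcal D_0$, without common invariants in $\mathrm{HH}^1(\mathcal D_0)$, on which this word takes the value $[\mp4e_0m]$. Set $y_{2r+1}=y_1^{-1}\cdots y_{2r}^{-1}$ and $y_j=1$ for $j>2r+1$.

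Let $\tau$ exchange the factors of $\mathcal D_0\otimes\mathcal D_0$. Let $\tau_j$ be its conjugate by $y_j\otimes1$ if $j$ is odd, and by $y_j^{-1}\otimes1$ if $j$ is even. Each $\tau_j$ comes with an action of $\mathbb Z/2$, and
$$\tau_1\cdots\tau_n=(y_1\cdots y_n)\otimes(y_1^{-1}\cdots y_n^{-1})=[\mp4e_0m].$$

The space $B\Gamma$ is a wedge of $n$ copies of $B\mathbb Z/2$ with one 2-cell attached along $\sigma_1\cdots\sigma_n$. As in Lemma 2.6, the involutions $\hat\sigma_j\otimes\tau_j$ therefore define a coefficient system with fibre $\mathcal D_0\otimes\mathcal D_0$. We tensor it with $\mathcal D_1$, on which $\Gamma$ acts through $\mathbb Z/2$ by $\sigma_j\mapsto\iota$. Then
$$\rho(\tilde\sigma_j)=(\tau_j\otimes\iota)[-1].$$
This acts on $\mathrm{HH}_{-e}(\mathcal D)$ by $(-1)^{e_0+f+1}=1$, so [CY] holds.

The last three $\tau_j$ are equal. Hence $\tilde\sigma_{n-2}\tilde\sigma_{n-1}^{-1}$ and $\tilde\sigma_{n-1}\tilde\sigma_n^{-1}$ lie in $\ker\rho$. They are neutral, because each fixes the arc through the two centres of rotation. So $\mathcal C$ is proper and Calabi–Yau by Propositions 2.15 and 3.4.

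Let $\Gamma_0\subset\Gamma$ be the fundamental group of the hyperelliptic double cover. On this surface, the two neutral elements represent simple closed geodesics meeting once. The elements $\tau_j\tau_n=y_j^{\pm1}\otimes y_j^{\mp1}$ have no common invariants in $\mathrm{HH}^1(\mathcal D_0\otimes\mathcal D_0)$, and they act trivially on its lowest Hochschild homology. So $(\Gamma_0,\mathcal D_0\otimes\mathcal D_0)$ satisfies [CY] and [H], and its category of closed curves $\mathcal C_0$ is smooth.

Tensor products and skew group categories preserve exact sequences, so
$$\mathcal C=(\mathcal C_0\otimes\mathcal D_1)\rtimes\mathbb Z/2.$$
Its diagonal is a summand of the bimodule induced from the diagonal of $\mathcal C_0\otimes\mathcal D_1$. Hence $\mathcal C$ is smooth.

It remains to compute $\mathrm{HH}^{\le2}(\mathcal C)$. By Lemma 3.2(3), $F_{\sigma_j}\cong\mathrm{HH}(\mathcal D;\tau\otimes\iota)$. This is the Hochschild homology of the fixed locus [Ba], a finite union of copies of $E^{e_0}$. The elliptic sectors therefore lie in degrees $\ge-e_0\ge4-d$. By (3.1) they do not contribute to $\mathrm{HH}^{\le2}(\mathcal C)$. In particular $\mathcal C$ is connected.

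Put $V=\mathrm{HH}_{1-e}(\mathcal D)$. We have $H_1(\Gamma;\mathbb C)=0$. We also have $H_0(\Gamma;V)=0$, because $\iota$ acts by $-1$ on $\mathrm{HH}^1(\mathcal D_1)$ and the rest of $\mathrm{HH}^1(\mathcal D)$ has no invariants. So (3.2) gives $\mathrm{HH}^1(\mathcal C)=0$.

The $\sigma_j$ act on $V$ by conjugate involutions, which must be nontrivial. Counting the Euler characteristic of $H_*(\Gamma;V)$ gives
$$\dim\mathrm{HH}^2(\mathcal C)\ge\dim H_1(\Gamma;V)\ge n-2\dim V=n-4e.$$
This tends to infinity with $m$. ∎

**Corollary 4.3.** For every $d\ge7$ there are connected, smooth and proper Calabi–Yau categories of dimension $d$ that have no bounded t-structure, and hence no Bridgeland stability condition.

*Proof.* Take $\mathcal C_m\otimes D^b(E^{d-4})$, with $\mathcal C_m$ of dimension four. It has $\mathcal C_m\otimes D^b(E^3)$ as a retract, so its $K_{-1}$ is nonzero by Proposition 3.8. A bounded t-structure forces $K_{-1}=0$ [AGH]. ∎

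**Remark 4.4.** The Hochschild dg Lie algebra of a smooth and proper Calabi–Yau category is homotopy abelian [Iw]. So the deformation space of $\mathcal C_m$ is smooth of dimension $\dim\mathrm{HH}^2(\mathcal C_m)$.

A smooth projective $d$-fold with trivial canonical bundle has $\dim\mathrm{HH}^1\le2d$, by the Beauville–Bogomolov decomposition [Be]. By (4.1), the categories of the first construction exceed this bound. They are therefore not even deformation equivalent to the derived category of a Calabi–Yau manifold.

## References

[Ab] M. Abouzaid, *A geometric criterion for generating the Fukaya category*, Publ. Math. IHÉS 112 (2010).

[AGH] B. Antieau, D. Gepner, J. Heller, *K-theoretic obstructions to bounded t-structures*, Invent. Math. 216 (2019).

[Ba] V. Baranovsky, *Orbifold cohomology as periodic cyclic homology*, Internat. J. Math. 14 (2003).

[Be] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).

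[BK] R. Bocklandt, J. van de Kreeke, *Deformations of gentle $A_\infty$-algebras*, arXiv:2304.10223.

[Bo] R. Bocklandt, *Noncommutative mirror symmetry for punctured surfaces*, Trans. Amer. Math. Soc. 368 (2016).

[BSW] S. Barmeier, S. Schroll, Z. Wang, *Deformations of partially wrapped Fukaya categories of surfaces*, arXiv:2512.16354.

[Cu] M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).

[DK] T. Dyckerhoff, M. Kapranov, *Triangulated surfaces in triangulated categories*, J. Eur. Math. Soc. 20 (2018).

[Ef] A. Efimov, *K-theory and localizing invariants of large categories*, arXiv:2405.12169.

[FP] J. Fine, D. Panov, *The diversity of symplectic Calabi–Yau 6-manifolds*, J. Topol. 6 (2013).

[Ga] S. Ganatra, *Automatically generating Fukaya categories and computing quantum cohomology*, arXiv:1605.07702.

[HKK] F. Haiden, L. Katzarkov, M. Kontsevich, *Flat surfaces and stability structures*, Publ. Math. IHÉS 126 (2017).

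[HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).

[IT] K. Igusa, G. Todorov, *Continuous Frobenius categories*, Abel Symposia 8 (2013).

[Iw] I. Iwanari, *Bogomolov–Tian–Todorov theorem for Calabi–Yau categories*, arXiv:2205.09298.

[Kr] H. Krause, *Smashing subcategories and the telescope conjecture – an algebraic approach*, Invent. Math. 139 (2000).

[Ku] A. Kuznetsov, *Calabi–Yau and fractional Calabi–Yau categories*, J. Reine Angew. Math. 753 (2019).

[Lu] J. Lurie, *Rotation invariance in algebraic K-theory*, preprint (2015).

[Mam] D. Mamaev, *Fukaya categories of surfaces with DG coefficients*, arXiv:2610.36119.

[Mat] A. Mathew, *Kaledin's degeneration theorem and topological Hochschild homology*, arXiv:1710.09045.

[Mu] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

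[Or] D. Orlov, *Smooth and proper noncommutative schemes and gluing of DG categories*, Adv. Math. 302 (2016).

[Sch] M. Schlichting, *Negative K-theory of derived categories*, Math. Z. 253 (2006).

[Sh] D. Shklyarov, *Hirzebruch–Riemann–Roch-type formula for DG algebras*, Proc. Lond. Math. Soc. 106 (2013).

[TV] B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. École Norm. Sup. 40 (2007).
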